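\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[french,english]{babel}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}{Question}
\newtheorem{THM}{Theorem}
\renewcommand{\theTHM}{\Alph{THM}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\mc}{\mathcal}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Pj}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\rato}{\dashrightarrow}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Num}{Num}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\numberwithin{equation}{section}

\begin{document}

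\title[Automorphisms beyond tori, surfaces and hyperk\"ahler manifolds]{On automorphisms which do not come from tori, surfaces or hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\texttt{AMS classification numbers: 14J32 (Calabi--Yau manifolds), 14J50 (Automorphisms), 14J28 (K3 and Enriques surfaces), 32H50 (Iteration).}

\begin{abstract}
In every even dimension $2m\geq 4$ we construct simply connected Calabi--Yau manifolds with holonomy $\SU(2m)$ whose K\"ahler cone is round and whose automorphism group is, up to a finite kernel, an arithmetic lattice of $O(1,9)$. Their automorphisms of positive entropy preserve no hypersurface and no foliation. No generically finite correspondence relates them to an automorphism of a torus, of a product or of a hyperk\"ahler manifold. The manifolds are obtained by smoothing symmetric powers of Enriques surfaces.
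\end{abstract}

\begin{otherlanguage}{french}
\begin{abstract}
En toute dimension paire $2m\geq 4$, nous construisons des vari\'et\'es de Calabi--Yau d'holonomie $\SU(2m)$ munies d'automorphismes d'entropie positive qui ne proviennent ni d'un tore, ni d'un produit, ni d'une vari\'et\'e hyperk\"ahl\'erienne. Elles s'obtiennent en lissant les puissances sym\'etriques des surfaces d'Enriques.
\end{abstract}
\end{otherlanguage}

An automorphism $f$ of a compact K\"ahler manifold $X$ has positive entropy exactly when $f^*$ has an eigenvalue of modulus $>1$ on $H^2(X,\C)$. On surfaces there are many such automorphisms, and the Hodge index theorem governs their action. For threefolds, Lo Bianco \cite{LBa} found constraints on $f^*$ which are independent of the Betti numbers, and tested their sharpness on complex tori.

The recourse to tori reflects a basic difficulty of the subject. In dimension $\geq 3$ very few automorphisms of positive entropy are known which are \emph{primitive}, i.e. which preserve no fibration; finding them is Problem 1.1 of \cite{OgICM}. Those which we know from the literature belong to three families:
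\begin{itemize}
\item affine maps of tori, and the maps they induce on resolutions of finite quotients \cite{OT,OgPisot};
\item maps induced by a surface automorphism on Hilbert schemes of points, or on their finite covers and quotients \cite{CO,OgPisot};
\item automorphisms of hyperk\"ahler manifolds \cite{AV,LBb}.
\end{itemize}
Up to iteration and generically finite maps, each of these is an automorphism of a torus, a product automorphism, or an automorphism of a hyperk\"ahler manifold. We say that it is \emph{commensurable} with one of them (Definition \ref{def:comm}). The second family does contain Calabi--Yau manifolds, the universal covers of Hilbert schemes of Enriques surfaces \cite{OS}. However their dynamics is a quotient of the dynamics on a product of K3 surfaces.

\begin{que}\label{que:main}
In dimension $d\geq 3$, is every primitive automorphism of positive entropy commensurable with an automorphism of one of these three kinds? In other words, does the remaining factor of the Beauville--Bogomolov decomposition, with holonomy $\SU(d)$, carry no dynamics of its own?
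\end{que}

We show that the answer is negative in every even dimension $d\geq 4$. A \emph{strict Calabi--Yau manifold} is a simply connected projective manifold $X$ with trivial canonical bundle such that $H^0(X,\Omega^p_X)=0$ for $0<p<\dim X$. The first result provides the manifolds.

\begin{THM}\label{thmA}
For every $m\geq 2$ there exists a strict Calabi--Yau manifold $X$ of dimension $2m$ with the following properties.
\begin{enumerate}
\item $b_2(X)=10$, and there is a rational quadratic form $q$ of signature $(1,9)$ on $H^2(X,\R)$ such that
$$\int_X\alpha^{2m}=\frac{(2m)!}{2^{m-1}m!}\,q(\alpha)^m .$$
\item The K\"ahler cone of $X$ is a connected component $\mc C$ of $\{q>0\}$, and the pseudo-effective cone is $\overline{\mc C}$.
\item $\Bir(X)=\Aut(X)$. This group acts on $H^2(X,\R)$ with finite kernel, and its image is an arithmetic lattice of $O(q)$.
\end{enumerate}
In particular $X$ admits automorphisms of positive entropy.
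\end{THM}

The proof is in Section \ref{sec:cones}. The second result describes the automorphisms.

\begin{THM}\label{thmB}
Let $X$ be as in Theorem \ref{thmA}, let $f\in\Aut(X)$ have positive entropy, and put $\lambda=\lambda_1(f)$. Then:
\begin{enumerate}
\item $\lambda$ is a quadratic or Salem number, and $\lambda_p(f)=\lambda^{\min(p,2m-p)}$ for all $p$;
\item $f$ has no periodic subvariety of odd dimension, in particular no periodic hypersurface;
\item every $f$-periodic saturated subsheaf of $T_X^{\otimes a}\otimes(\Omega_X^1)^{\otimes b}$ is the subbundle associated with an $\SL_{2m}(\C)$-subrepresentation; in particular no iterate of $f$ preserves a non-trivial distribution, foliation or fibration;
\item every birational map of a projective manifold $X'$ which is commensurable with $f$ is primitive, and $H^0(X',\Omega^p_{X'})=0$ for $0<p<2m$.
\end{enumerate}
Hence $f$ is not commensurable with an automorphism of a torus, with a product automorphism, or with an automorphism of a hyperk\"ahler manifold.
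\end{THM}

See Section \ref{sec:dynamics} for the proof. Both theorems rest on the following construction.

\begin{THM}\label{thmC}
Let $E$ be any Enriques surface and let $m\geq 2$. The symmetric power $E^{(m)}$ is the central fibre of a flat projective family over the disc whose other fibres are smooth. A finite index subgroup of $\Aut(E)$ acts on this family fibre by fibre, extending its action on $E^{(m)}$. The smooth fibres have fundamental group $\Z/2$, and their universal covers are strict Calabi--Yau manifolds with $b_2=10$.
\end{THM}

For the proof see Propositions \ref{prop:fixed}, \ref{prop:canonical}, \ref{prop:pi1} and \ref{prop:b2}.

The closest earlier construction is that of Oguiso and Schr\"oer \cite{OS}, who \emph{resolve} $E^{(m)}$ by the Hilbert scheme $E^{[m]}$. Their Calabi--Yau manifolds have $b_2\geq 11$, so they are not homeomorphic to ours. Moreover all small deformations of $E^{[m]}$ are again Hilbert schemes \cite{Fa}, so the exceptional divisor cannot be deformed away.

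Here we \emph{smooth} $E^{(m)}$ instead. We view it as the fixed locus of an involution of the $2m$-th symmetric power of a K3 surface, and we smooth the latter together with the involution. The idea of deforming an antisymplectic involution through a divisorial contraction, by means of theorems of Namikawa \cite{Na} and Markman \cite{Ma10}, is taken from Flapan, Macr\`i, O'Grady and Sacc\`a \cite[\S 2]{FMOS}. They apply it to involutions whose invariant lattice has rank one, and we claim no novelty for the existence of such deformed involutions. What is new is that for the Enriques involution the fixed locus is covered by a strict Calabi--Yau manifold, which keeps the automorphisms of the surface and loses every trace of the product structure.

Section \ref{sec:tools} collects the tools, and Section \ref{sec:surfaces} deals with Enriques surfaces and their symmetric powers. The smoothing is constructed in Section \ref{sec:smoothing} and its topology is computed in Section \ref{sec:topology}. Sections \ref{sec:cones} and \ref{sec:dynamics} contain the proofs of Theorems \ref{thmA} and \ref{thmB}. In Section \ref{sec:odd} we explain why the dimension has to be even, and list what is left open.

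\section{Introduction and main tools}\label{sec:tools}

We work over $\C$. A \emph{family} is a proper flat holomorphic map $\mc Z\to\Delta$ to a disc centred at $0$, with fibres $Z_t$. We shrink $\Delta$ finitely many times without further notice. In particular we always assume that the inclusion $Z_0\subset\mc Z$ is a homotopy equivalence.

\subsection{Dynamical degrees and commensurability}

Let $f$ be an automorphism of a compact K\"ahler manifold $X$ of dimension $d$, and let $\kappa$ be a K\"ahler class. The dynamical degrees of $f$ are
$$\lambda_p(f)=\lim_{k\to+\infty}\left(\int_X (f^k)^*\kappa^p\wedge\kappa^{d-p}\right)^{1/k}.$$
The number $\lambda_1(f)$ is the spectral radius of $f^*$ on $H^{1,1}(X)$. By theorems of Gromov and Yomdin, the topological entropy of $f$ is $\max_p\log\lambda_p(f)$, and it is positive if and only if $\lambda_1(f)>1$; see \cite[\S 1]{LBa}.

A birational map $f$ of a projective variety $X$ is \emph{imprimitive} if there are a dominant rational map $\psi\colon X\rato B$ with $0<\dim B<\dim X$ and $g\in\Bir(B)$ such that $\psi\circ f=g\circ\psi$. Otherwise it is \emph{primitive}.

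\begin{dfn}\label{def:comm}
Two birational maps $f\in\Bir(X)$ and $f'\in\Bir(X')$ are \emph{commensurable} if there exist a projective variety $Z$, a map $h\in\Bir(Z)$, dominant generically finite rational maps $\phi\colon Z\rato X$ and $\phi'\colon Z\rato X'$, and integers $k,k'\geq1$ such that
$$\phi\circ h=f^k\circ\phi,\qquad \phi'\circ h=(f')^{k'}\circ\phi'.$$
\end{dfn}

\subsection{Holonomy}

Let $X$ be a strict Calabi--Yau manifold of dimension $d$. By Yau's theorem every K\"ahler class $\kappa$ contains a Ricci-flat metric. Its holonomy group is $\SU(d)$ \cite{Be}: in the decomposition theorem, any other possibility would produce a holomorphic $p$-form with $0<p<d$.

\begin{lemma}\label{lem:parallel}
Let $\mc G\subset T_X^{\otimes a}\otimes(\Omega^1_X)^{\otimes b}$ be a saturated subsheaf. If $\int_X c_1(\mc G)\wedge\kappa^{d-1}=0$ for some K\"ahler class $\kappa$, then $\mc G$ is the subbundle associated with an $\SL_d(\C)$-subrepresentation.
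\end{lemma}

\begin{proof}
The Ricci-flat metric in $\kappa$ induces a Hermite--Einstein metric of slope $0$ on the tensor bundle. A saturated subsheaf of the same slope is a parallel subbundle \cite[Theorem V.8.3 and its proof]{Ko}. Thus $\mc G$ corresponds to a subspace invariant under $\SU(d)$, which is Zariski dense in $\SL_d(\C)$.
\end{proof}

\subsection{Deformations of symmetric powers of K3 surfaces}\label{ss:def}

Let $S$ be a projective K3 surface with holomorphic $2$-form $\sigma$, and let $n\geq2$. Put $Y=S^{(n)}$ and $M=S^{[n]}$, and let $c\colon M\to Y$ be the Hilbert--Chow morphism. For the Beauville--Bogomolov form $q_M$ there is an orthogonal decomposition
$$H^2(M,\C)=H^2(S,\C)\oplus\C\delta,\qquad q_M(\delta)=-2(n-1),$$
where $2\delta$ is the class of the exceptional divisor and $H^2(S,\C)=c^*H^2(Y,\C)$. The local Torelli theorem identifies the Kuranishi space $\Def(M)$ with the germ at $[\sigma]$ of the quadric $\{q_M=0\}\subset\Pj(H^2(M,\C))$; see \cite{Be}.

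Neither $M$ nor $Y$ has non-zero vector fields. Hence their Kuranishi families are universal, and every automorphism of $S$ extends uniquely to an automorphism of the germ of each family. Its action on $\Def(M)$ is the one induced by its action on $H^2(M,\C)$.

\begin{thm}[Namikawa, Markman]\label{thm:NM}
The morphism $c$ extends to a morphism between the Kuranishi families of $M$ and $Y$, lying over a natural map $\mu\colon\Def(M)\to\Def(Y)$. The map $\mu$ is a ramified double cover. Its covering involution is induced by the reflection $w$ of $H^2(M,\C)$ which fixes $H^2(S,\C)$ and sends $\delta$ to $-\delta$.
\end{thm}

This is \cite[Theorem 2.2]{Na} together with \cite[Theorem 1.4]{Ma10}; for the reflection see also \cite{Ma13}, and compare \cite[\S 2]{FMOS}. Since $\mu$ is natural, it is $\Aut(S)$-equivariant.

\section{The case of surfaces}\label{sec:surfaces}

\subsection{Enriques surfaces}\label{ss:enriques}

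From now on $E$ is an Enriques surface, $\pi\colon S\to E$ is its K3 cover, and $\iota$ is the covering involution. Thus $\iota$ has no fixed point and $\iota^*\sigma=-\sigma$. The lattice $\Num(E)=H^2(E,\Z)/\text{torsion}$ has signature $(1,9)$, and we denote its intersection form by $q$.

The surface $E$ is \emph{unnodal} if it contains no smooth rational curve. A very general Enriques surface is unnodal. In that case all curves have non-negative self-intersection, so the ample cone of $E$ is a connected component $\mc C$ of $\{q>0\}$.

\begin{thm}[Dolgachev \cite{Do}]\label{thm:Dol}
The group $\Aut(E)$ acts on $\Num(E)$ with finite kernel. Let $A$ be its image, and let $W$ be the group generated by the reflections in smooth rational curves. Then $W\rtimes A$ has finite index in $O(\Num(E))$.
\end{thm}

In particular $\Aut(E)$ is finitely generated, and $A$ has finite index in $O(\Num(E))$ if $E$ is unnodal. Put
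$$\Gamma=\{g\in\Aut(S)\ ;\ g\iota=\iota g,\ g^*\sigma=\sigma\}.$$
The automorphism group of a projective K3 surface acts on $\C\sigma$ through a finite group. Therefore $\Gamma$ embeds in $\Aut(E)$ as a subgroup of finite index, and $\Gamma$ is finitely generated.

\subsection{The double cover of the symmetric power}\label{ss:X0}

Fix $m\geq2$. The group $B=\langle\iota\rangle^m\rtimes\mathfrak S_m$ acts on $S^m$ with quotient $E^{(m)}$. Let $G\subset B$ be the subgroup of index two formed by the elements which involve an even number of factors $\iota$, and put
$$X_0=S^m/G .$$
For $i<j$ define $r^\pm_{ij}\in G$ by
$$r^+_{ij}\colon(x_i,x_j)\mapsto(x_j,x_i),\qquad r^-_{ij}\colon(x_i,x_j)\mapsto(\iota x_j,\iota x_i),$$
the other coordinates being fixed. These \emph{reflections} generate $G$. Their fixed loci
$$R^+_{ij}=\{x_j=x_i\},\qquad R^-_{ij}=\{x_j=\iota x_i\}$$
are called \emph{mirrors}. Each mirror is isomorphic to $S^{m-1}$, and two distinct mirrors are disjoint or meet in codimension $4$. The product $\epsilon_{ij}=r^+_{ij}r^-_{ij}\in G$ acts by $\iota$ on the factors $i$ and $j$. We write $p_i\colon S^m\to S$ for the projections.

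\begin{lemma}\label{lem:X0}
\begin{enumerate}
\item The stabilizer in $B$ of a point of $S^m$ is generated by the reflections which fix it. In particular $X_0\to E^{(m)}$ is an \'etale double cover.
\item $X_0$ is Cohen--Macaulay, $\omega_{X_0}\cong\mc O_{X_0}$, and $H^p(X_0,\mc O_{X_0})=0$ for $0<p<2m$.
\item There is a $\Gamma$-equivariant isomorphism $H^2(E,\Q)\to H^2(X_0,\Q)$, $a\mapsto\alpha$, such that $\alpha$ is ample whenever $a$ is, and
\begin{equation}\label{eq:fujiki}
\int_{X_0}\alpha^{2m}=\frac{(2m)!}{2^{m-1}m!}\,q(a)^m .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The group $\langle\iota\rangle^m$ acts freely. So the stabilizer of $x$ maps isomorphically onto the stabilizer in $\mathfrak S_m$ of the image of $x$ in $E^m$. The latter is generated by the transpositions $(ij)$ with $\pi(x_i)=\pi(x_j)$, and these lift to reflections fixing $x$. All stabilizers therefore lie in $G$.

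(2) Quotient singularities are Cohen--Macaulay. The group $G$ acts freely in codimension one and preserves $p_1^*\sigma\wedge\dots\wedge p_m^*\sigma$, so $\omega_{X_0}$ is trivial. The space $H^*(S^m,\mc O)$ has the basis $\bar\sigma_I=\bigwedge_{i\in I}p_i^*\bar\sigma$, where $I\subset\{1,\dots,m\}$, and the $\epsilon_{ij}$ act diagonally in this basis. If exactly one of $i,j$ lies in $I$, then $\epsilon_{ij}^*\bar\sigma_I=-\bar\sigma_I$. Hence there are no invariants in degrees $0<p<2m$.

(3) We have $H^2(S^m,\Q)=\bigoplus_i p_i^*H^2(S,\Q)$. A class is invariant under all the $\epsilon_{ij}$ if and only if each of its components is $\iota$-invariant. Thus the $G$-invariant classes are the classes $\alpha=\sum_ip_i^*\pi^*a$. The assertion on ampleness is clear. Since $\int_S(\pi^*a)^2=2q(a)$, we get $\int_{S^m}\alpha^{2m}=(2m)!\,q(a)^m$. Finally $|G|=2^{m-1}m!$.
\end{proof}

\section{The new manifolds: construction of the smoothing}\label{sec:smoothing}

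We use the notation of \S\ref{ss:def} with $n=2m$, so that $Y=S^{(2m)}$ and $M=S^{[2m]}$.

\subsection{An equivariant smoothing of $S^{(2m)}$}

Normalize $\sigma$ so that the Beauville--Bogomolov pairing satisfies $q_M(\sigma,\bar\sigma)=n-1$, and put
$$\sigma_t=\sigma+t\delta+t^2\bar\sigma .$$
Then $q_M(\sigma_t)=2t^2(n-1)-2t^2(n-1)=0$. So $t\mapsto[\sigma_t]$ defines a map $\Delta\to\Def(M)$. Let $\mc M\to\Delta$ and $\mc Y\to\Delta$ be the pull-backs of the two Kuranishi families, by this map and by its composition with $\mu$ respectively. Let $C\colon\mc M\to\mc Y$ be the morphism extending $c$.

\begin{lemma}\label{lem:Ysmooth}
The map $C$ is an isomorphism over $\Delta\setminus\{0\}$. In particular $\mc Y\to\Delta$ is smooth over $\Delta\setminus\{0\}$.
\end{lemma}

\begin{proof}
The space $\mc Y$ is normal because $Y$ is normal, and $C$ is proper and bimeromorphic. It is therefore enough to show that $C$ has finite fibres over $t\neq0$.

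An ample class of $S$ has positive square and is orthogonal to $\sigma_t$. Hence $M_t$ is projective by Huybrechts' criterion \cite{Hu}. A positive-dimensional fibre of $C$ would thus contain a curve $\gamma\subset M_t$.

Such a curve pairs to zero with $C^*H^2(\mc Y,\C)=H^2(S,\C)$, in particular with $\sigma$ and $\bar\sigma$. It also pairs to zero with $\sigma_t$, which is of type $(2,0)$ on $M_t$. Since $t\neq0$, it pairs to zero with $\delta$, hence with all of $H^2(M_t,\C)$. This is impossible on a projective manifold.
\end{proof}

\begin{lemma}\label{lem:action}
The action of $\Gamma\times\langle\iota\rangle$ on $Y$ extends to an action on $\mc Y$ which preserves every fibre.
\end{lemma}

\begin{proof}
The elements of $\Gamma$ fix $\sigma$, $\bar\sigma$ and $\delta$, hence they fix $\sigma_t$. The involution $\iota$ does not fix $[\sigma_t]$, but
$$\iota^*\sigma_t=-\sigma+t\delta-t^2\bar\sigma=-w(\sigma_t).$$
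By Theorem \ref{thm:NM}, every element of $\Gamma\times\langle\iota\rangle$ therefore fixes the points $\mu([\sigma_t])\in\Def(Y)$. Consequently it induces an automorphism, over $\Delta$, of the germ of $\mc Y$ along $Y$.

These extensions are unique, so they define an action on the germ. The group is finitely generated, so we can shrink $\Delta$ until all the generators act on $\mc Y$. The relations among them hold near $Y$, hence on all of $\mc Y$.
\end{proof}

Note that $\iota$ does \emph{not} act fibrewise on $\mc M$, since it sends $M_t$ to $M_{-t}$. This is why one has to work with the singular variety $Y$.

\subsection{The fixed locus}

Let $\mc F\subset\mc Y$ be the fixed subspace of $\iota$, i.e. the inverse image of the diagonal under $(\mathrm{id},\iota)\colon\mc Y\to\mc Y\times_\Delta\mc Y$, with its natural structure of complex space. Its fibre $F_t$ is the fixed subspace of $\iota$ in $Y_t$. Since $\Gamma$ commutes with $\iota$, it acts on $\mc F$.

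\begin{prop}\label{prop:fixed}
The central fibre $F_0$ is $\Gamma$-equivariantly isomorphic to $E^{(m)}$. The map $\mc F\to\Delta$ is flat, and it is smooth over $\Delta\setminus\{0\}$.
\end{prop}

\begin{proof}
Since $\iota$ acts freely on $S$, the invariant cycles of degree $2m$ are exactly the cycles $\pi^*z$ with $z\in E^{(m)}$. Write such a cycle as
$$y=\sum_i n_i\,(x_i+\iota x_i),$$
where the points $\pi(x_i)$ are distinct. Choose neighbourhoods $U_i$ of the $x_i$ such that all the sets $U_i$ and $\iota U_i$ are pairwise disjoint, and put $P=\prod_iU_i^{(n_i)}$.

Identifying $\iota U_i$ with $U_i$ by means of $\iota$, we see that $y$ has a neighbourhood isomorphic to $P\times P$, on which $\iota$ exchanges the two factors. The fixed subspace is the diagonal $P$, with its reduced structure, and $P$ is a neighbourhood of $z$ in $E^{(m)}$. Hence $z\mapsto\pi^*z$ is an isomorphism $E^{(m)}\to F_0$.

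At a fixed point where $\mc Y\to\Delta$ is smooth, we can linearize $\iota$ in coordinates which include $t$. So $\mc F\to\Delta$ is smooth at such a point. This applies to all points over $t\neq 0$, by Lemma \ref{lem:Ysmooth}. It also applies to the dense open subset of $F_0$ formed by the reduced cycles.

It remains to prove flatness along $F_0$. Let $\mc I\subset\mc O_{\mc F}$ be the coherent ideal of sections killed by a power of $t$. Since $\mc O_{\mc F}/\mc I$ has no $t$-torsion, $\mc I/t\mc I$ injects into $\mc O_{F_0}$. It vanishes on a dense open subset of the reduced space $F_0$, so it is zero. By Nakayama's lemma $\mc I=0$ near $F_0$.
\end{proof}

\subsection{The double cover}

As $F_0\subset\mc F$ is a homotopy equivalence, the \'etale double cover $X_0\to F_0$ of Lemma \ref{lem:X0} extends to an \'etale double cover $\mc X\to\mc F$. The diagonal action of $\Gamma$ on $S^m$ commutes with $G$, so $\Gamma$ acts on $X_0$. This action extends uniquely to an action on $\mc X$ which lifts the action on $\mc F$.

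\begin{prop}\label{prop:canonical}
Restriction gives an isomorphism $\Pic(\mc X)\cong\Pic(X_0)=H^2(X_0,\Z)$, and the families $\mc X$ and $\mc F$ are projective. For $t\neq0$ the fibre $X_t$ is a connected projective manifold of dimension $2m$ with trivial canonical bundle, and $H^0(X_t,\Omega^p_{X_t})=0$ for $0<p<2m$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:X0} and semicontinuity, $h^0(\mc O_{X_t})=1$ and $h^p(\mc O_{X_t})=0$ for $0<p<2m$ and all $t$. Since $2m>2$ and $\Delta$ is Stein, we get $H^1(\mc X,\mc O)=H^2(\mc X,\mc O)=0$. The exponential sequence then gives
$$\Pic(\mc X)=H^2(\mc X,\Z)=H^2(X_0,\Z)=\Pic(X_0).$$
In particular an ample line bundle on $X_0$ extends to $\mc X$. So $\mc X$ is projective over $\Delta$, and so is its quotient $\mc F$.

The fibres are Gorenstein, so $\omega_{\mc X/\Delta}$ is a line bundle. It is trivial on $X_0$, hence it is trivial. The last assertion follows from Hodge symmetry.
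\end{proof}

\section{The new manifolds: topology, proof of Theorem \ref{thmC}}\label{sec:topology}

The manifolds $X_t$, $t\neq0$, are all diffeomorphic, so in this section we may take $t$ as small as we like. The strategy is the following.
\begin{enumerate}
\item We cut the family by linear subspaces, so that only the simplest singularities of $X_0$ remain.
\item We compute $\pi_1(X_t)$ on a family of surfaces.
\item We compute $b_2(X_t)$ on a family of threefolds. The point is that smoothing the singularities creates no new class in degree two, whereas resolving them does.
\end{enumerate}

\subsection{Linear sections}\label{ss:sections}

Embed $\mc X$ in $\Pj^N\times\Delta$, and let $\phi\colon S^m\to X_0\subset\Pj^N$ be the quotient map. Choose a general flag of linear subspaces $\Lambda_2\subset\Lambda_3\subset\dots\subset\Lambda_{2m}=\Pj^N$, where $\Lambda_k$ has codimension $2m-k$. Put
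$$\mc W_k=\mc X\cap(\Lambda_k\times\Delta),\qquad \widehat W_k=\phi^{-1}(\Lambda_k).$$

The map $\phi$ is finite. By Bertini's theorem, $\widehat W_k$ is smooth of dimension $k$, it is transverse to all the mirrors, and for $k<2m$ it is an ample divisor of $\widehat W_{k+1}$. For $k\leq3$ it avoids the intersections of distinct mirrors. Applying the Lefschetz theorems in $S^m$ and in each mirror $R\cong S^{m-1}$, we obtain:
\begin{itemize}
\item[(a)] $\widehat W_2$ is simply connected and meets every mirror;
\item[(b)] $H^2(\widehat W_3,\C)=H^2(S^m,\C)$, and $C_R=\widehat W_3\cap R$ is a smooth connected curve for every mirror $R$.
\end{itemize}

The equations of $\Lambda_k$ form a regular sequence on the Cohen--Macaulay variety $X_0$, so $\mc W_k$ is flat over $\Delta$. Taking $G$-invariants is exact, so the central fibre of $\mc W_k$ is $W_{k,0}=\widehat W_k/G$. By Lemma \ref{lem:X0}(1), for $k\leq 3$ its singularities are locally isomorphic to $(\C^2/\pm1)\times\C^{k-2}$.

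We may also assume that the flag is transverse to one given smooth fibre of $\mc X$. The values of $t$ for which some $W_{k,t}$ is not smooth of dimension $k$ then form a proper analytic subset of the disc. So all the $W_{k,t}$ are smooth for small $t\neq0$, and the Lefschetz theorems give
\begin{equation}\label{eq:lef}
\pi_1(X_t)=\pi_1(W_{2,t}),\qquad H^{1,1}(X_t)=H^{1,1}(W_{3,t}).
\end{equation}

\subsection{The fundamental group}

\begin{prop}\label{prop:pi1}
For $t\neq0$ the manifold $X_t$ is simply connected. Hence it is a strict Calabi--Yau manifold, and $\pi_1(F_t)=\Z/2$.
\end{prop}

\begin{proof}
By (a) and Armstrong's theorem \cite{Ar}, the group $\pi_1(\widehat W_2/G)$ is the quotient of $G$ by the subgroup generated by the elements which have a fixed point in $\widehat W_2$. All the reflections have one, and they generate $G$. So $W_{2,0}$ is simply connected.

The singularities of $W_{2,0}$ are ordinary double points. Topologically, $W_{2,t}$ is obtained by replacing a contractible neighbourhood of each of them by its Milnor fibre, which is homotopy equivalent to the $2$-sphere. By van Kampen's theorem this does not change the fundamental group. We conclude by \eqref{eq:lef} and Proposition \ref{prop:canonical}.
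\end{proof}

\subsection{The second Betti number}

Write $\widehat W=\widehat W_3$ and $W=W_{3,0}$, and let $\phi\colon\widehat W\to W$ be the quotient map. We denote by $\Omega^1_W$ the sheaf of K\"ahler differentials.

Let $R$ be the mirror of a reflection $r$. Along $C_R$ the tangent bundle of $\widehat W$ splits as $T_{C_R}\oplus N_R$, where $N_R$ is the $(-1)$-eigenbundle of $r$; it has rank two. For a $1$-form $\beta$ on an open subset of $\widehat W$, let $\rho_R(\beta)$ be the restriction of $d\beta$ to $\bigwedge^2N_R$. It is a local section of $\det N_R^*$.

\begin{lemma}\label{lem:sequence}
The maps $\rho_R$ give an exact sequence of $\mc O_W$-modules
$$0\longrightarrow\Omega^1_W\longrightarrow(\phi_*\Omega^1_{\widehat W})^G\overset{\rho}{\longrightarrow}\Big(\bigoplus_R\phi_*\det N_R^*\Big)^G .$$
\end{lemma}

\begin{proof}
The statement is local, and it is clear away from the curves $C_R$. Near a point of $C_R$ choose coordinates $(x,y,z)$ in which $r(x,y,z)=(-x,-y,z)$. The differential of an invariant function vanishes on $N_R$. This shows that $\rho$ is $\mc O_W$-linear and that it kills the image of $\Omega^1_W$.

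The invariant $1$-forms are generated by $d(x^2)$, $d(xy)$, $d(y^2)$, $dz$ and $\eta=x\,dy-y\,dx$. We have
\begin{gather*}
x^2\eta=x^2d(xy)-xy\,d(x^2),\qquad y^2\eta=xy\,d(y^2)-y^2d(xy),\\
2xy\,\eta=x^2d(y^2)-y^2d(x^2).
\end{gather*}
So every invariant form is the sum of a K\"ahler differential and of a form $h(z)\eta$. Since $\rho_R(h(z)\eta)=2h(z)\,dx\wedge dy$, the sequence is exact in the middle.

Finally, $W$ is locally a hypersurface of $\C^4$, so $\Omega^1_W$ has a resolution $0\to\mc O_W\to\mc O_W^4\to\Omega^1_W\to0$. Its depth is thus at least $2$, and it has no non-zero section supported on a curve. Hence the first map is injective.
\end{proof}

\begin{lemma}\label{lem:h1}
$\dim H^1(W,\Omega^1_W)\leq10$.
\end{lemma}

\begin{proof}
Let $R=R^\pm_{ij}$. By transversality, $N_R$ is the whole $(-1)$-eigenbundle of $r^\pm_{ij}$ in $T_{S^m}|_{C_R}$. The projection $p_i$ therefore identifies $N_R$ with $p_i^*T_S$, and $p_i^*\sigma$ trivializes $\det N_R^*$. Since $C_R$ is compact and connected,
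$$H^0(C_R,\det N_R^*)=\C\cdot p_i^*\sigma .$$
The element $\epsilon_{ij}\in G$ commutes with $r^\pm_{ij}$, so it preserves $C_R$ and $N_R$. It sends $p_i^*\sigma$ to $-p_i^*\sigma$.

It follows that the last sheaf in Lemma \ref{lem:sequence} has no non-zero global section, and the same holds for the image of $\rho$. The long exact sequence gives
$$H^1(W,\Omega^1_W)\hookrightarrow H^1(\widehat W,\Omega^1_{\widehat W})^G\subset H^2(\widehat W,\C)^G=H^2(S^m,\C)^G,$$
where we used (b). The last space has dimension $10$ by Lemma \ref{lem:X0}(3).
\end{proof}

\begin{prop}\label{prop:b2}
For $t\neq0$, the map $H^2(X_0,\Q)=H^2(\mc X,\Q)\to H^2(X_t,\Q)$ is a $\Gamma$-equivariant isomorphism which preserves intersection numbers. In particular $b_2(X_t)=10$.
\end{prop}

\begin{proof}
All these classes come from line bundles on $\mc X$, so their intersection numbers are constant in the flat family. By \eqref{eq:fujiki} and the non-degeneracy of $q$, the map is injective.

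The family $\mc W_3$ is locally a hypersurface of $\C^4\times\Delta$, since it is a deformation of hypersurface singularities. The conormal sequence presents $\Omega^1_{\mc W_3/\Delta}$ locally as the cokernel of a map $\mc O\to\mc O^4$. This map is injective on every fibre, because the fibres are reduced. Hence $\Omega^1_{\mc W_3/\Delta}$ is flat over $\Delta$. By semicontinuity and Lemma \ref{lem:h1}, we get $h^{1,1}(W_{3,t})\leq10$ for small $t\neq0$. Since $h^{2,0}(X_t)=0$, it follows from \eqref{eq:lef} that $b_2(X_t)\leq10$.
\end{proof}

This completes the proof of Theorem \ref{thmC}.

\section{The new manifolds: cones and automorphisms, proof of Theorem \ref{thmA}}\label{sec:cones}

Suppose now that $E$ is unnodal. By Lemma \ref{lem:X0}(3) and Proposition \ref{prop:b2}, we may identify $H^2(X_t,\Q)$ with $H^2(E,\Q)$, compatibly with the action of $\Gamma$. Then \eqref{eq:fujiki} is assertion (1) of Theorem \ref{thmA}. We write $c_m$ for the constant in this formula. By polarization,
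\begin{equation}\label{eq:polar}
\int_{X_t}\beta\wedge\alpha^{2m-1}=c_m\,q(\beta,\alpha)\,q(\alpha)^{m-1}.
\end{equation}

\subsection{The cones}

Every rational class in the ample cone $\mc C$ of $E$ is ample on $X_0$, and a multiple of it extends to a line bundle on $\mc X$. Ampleness is a Zariski open condition on the base of a family. So such a class is ample on $X_t$ for all $t$ outside a discrete subset of $\Delta$. Since there are only countably many rational classes, we can fix $t\neq0$ such that all of them are ample on $X_t$. We put $X=X_t$.

\begin{prop}\label{prop:cones}
The K\"ahler cone of $X$ is $\mc C$, and its pseudo-effective cone is $\overline{\mc C}$.
\end{prop}

\begin{proof}
The K\"ahler cone is convex and contains all the rational points of the open cone $\mc C$, so it contains $\mc C$. It is connected, and $q$ does not vanish on it by \eqref{eq:fujiki}. Hence it equals $\mc C$.

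If $\beta$ is pseudo-effective, \eqref{eq:polar} gives $q(\beta,\alpha)\geq0$ for all $\alpha\in\mc C$. The cone $\overline{\mc C}$ is self-dual, so $\beta\in\overline{\mc C}$. The other inclusion is clear.
\end{proof}

Thus every big divisor on $X$ is ample. In particular $X$ has no non-trivial birational contraction.

\subsection{The automorphism group}

\begin{prop}\label{prop:aut}
We have $\Bir(X)=\Aut(X)$. This group acts on $H^2(X,\R)$ with finite kernel, and its image is commensurable with $O(\Num(E))$.
\end{prop}

\begin{proof}
Since $K_X$ is trivial, a birational self-map of $X$ is an isomorphism in codimension one. It pulls an ample divisor back to a big divisor, which is ample by Proposition \ref{prop:cones}. Hence it is an automorphism.

We have $H^0(X,T_X)\cong H^0(X,\Omega_X^{2m-1})=0$. So the group of automorphisms fixing a K\"ahler class is finite \cite{Li}, and the kernel of the action is finite.

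An automorphism preserves $q^m$, so it multiplies $q$ by $\pm1$. The sign is $+$ because $q$ has signature $(1,9)$. The image of $\Aut(X)$ is therefore contained in the stabilizer in $O(q)$ of the lattice $H^2(X,\Z)$, which is commensurable with $\Num(E)$. On the other hand it contains the image of $\Gamma$, which has finite index in $O(\Num(E))$ by Theorem \ref{thm:Dol}.
\end{proof}

A lattice of $O(1,9)$ contains elements of spectral radius $>1$. So $X$ has automorphisms of positive entropy, and Theorem \ref{thmA} is proved.

\section{The new automorphisms: proof of Theorem \ref{thmB}}\label{sec:dynamics}

Let $X$ be as in Theorem \ref{thmA}, and let $f\in\Aut(X)$ satisfy $\lambda=\lambda_1(f)>1$. Then $f^*$ is a loxodromic isometry of $(H^2(X,\R),q)$ which preserves a lattice and the cone $\mc C$. As in the case of surfaces \cite[\S 2]{LBa}, it follows that $\lambda$ is a quadratic or Salem number, and that there are non-zero isotropic classes $\theta_\pm\in\overline{\mc C}$ with
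$$f^*\theta_\pm=\lambda^{\pm1}\theta_\pm,\qquad q(\theta_+,\theta_-)>0 .$$
By Theorem \ref{thmA}(2),
\begin{equation}\label{eq:kahler}
\kappa=\theta_++\theta_-\quad\text{is a K\"ahler class.}
\end{equation}
On the Oguiso--Schr\"oer manifolds the analogous class is only nef and big. The whole of Theorem \ref{thmB} comes from this difference.

\subsection{Dynamical degrees}

The following computation is the one made by Oguiso for hyperk\"ahler manifolds \cite{Og09}. Apply Theorem \ref{thmA}(1) to $x\theta_++y\theta_-$. We find that $\int_X\theta_+^a\wedge\theta_-^{2m-a}$ is zero for $a\neq m$ and positive for $a=m$. Hence
$$\int_X(f^k)^*\kappa^p\wedge\kappa^{2m-p}=\sum_{j}\binom pj\binom{2m-p}{m-j}\lambda^{k(2j-p)}\int_X\theta_+^m\wedge\theta_-^m .$$
The largest index which occurs is $j=\min(p,m)$. So $\lambda_p(f)=\lambda^{\min(p,2m-p)}$, which proves (1). The entropy of $f$ is $m\log\lambda$.

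\subsection{Periodic subvarieties and subsheaves}

Let $V\subset X$ be an irreducible subvariety of odd dimension $e$, with $f^k(V)=V$ for some $k\geq1$. For $0\leq a\leq e$ we have
$$\int_V\theta_+^a\wedge\theta_-^{e-a}=\int_V(f^k)^*(\theta_+^a\wedge\theta_-^{e-a})=\lambda^{k(2a-e)}\int_V\theta_+^a\wedge\theta_-^{e-a}.$$
Since $2a\neq e$, all these integrals vanish. Thus $\int_V\kappa^e=0$, which contradicts \eqref{eq:kahler}. This proves (2).

Now let $\mc G$ be a saturated subsheaf of a tensor bundle which is invariant under $f^k$. The class $c_1(\mc G)$ is fixed by $(f^k)^*$, so it is $q$-orthogonal to $\theta_+$ and $\theta_-$. By \eqref{eq:polar},
$$\int_Xc_1(\mc G)\wedge\kappa^{2m-1}=0,$$
and Lemma \ref{lem:parallel} applies. The standard representation of $\SL_{2m}(\C)$ is irreducible, so $T_X$ has no periodic subsheaf of rank strictly between $0$ and $2m$. An equivariant fibration would define such a subsheaf. This proves (3).

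\begin{rem}
The exterior powers of the standard representation are irreducible as well. So for $0<p<2m$, no non-zero meromorphic $p$-form or $p$-vector field is preserved by $f$, even up to a meromorphic factor.
\end{rem}

\subsection{Equivariant covers}

\begin{prop}\label{prop:covers}
Let $Z$ be a projective variety, let $h\in\Bir(Z)$, and let $\phi\colon Z\rato X$ be a dominant generically finite rational map with $\phi\circ h=f^k\circ\phi$ for some $k\geq1$. Then $\phi$ is birational.
\end{prop}

\begin{proof}
Replace $Z$ by the normalization of $X$ in the field $\C(Z)$. Then $\phi$ is a finite morphism. Since $f^k$ is biregular, $h$ is an automorphism of $Z$. The branch locus of $\phi$ is thus invariant under $f^k$.

By purity, the branch locus is empty or a hypersurface. In the second case its components would be periodic, which is excluded by (2). Hence $\phi$ is \'etale. It is an isomorphism because $X$ is simply connected.
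\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thmB}]
Let $f'\in\Bir(X')$ be commensurable with $f$. By Proposition \ref{prop:covers} there is a dominant generically finite rational map $\psi\colon X\rato X'$ with $\psi\circ f^k=(f')^{k'}\circ\psi$.

Holomorphic forms on $X'$ pull back injectively to $X$. Hence $H^0(X',\Omega^p_{X'})=0$ for $0<p<2m$. Composing $\psi$ with an $f'$-equivariant fibration would show that $f^k$ is imprimitive, which contradicts (3). This proves (4).

Finally, a torus carries holomorphic $1$-forms, a hyperk\"ahler manifold carries a holomorphic $2$-form, and a product automorphism is imprimitive. The last assertion of the theorem follows.
\end{proof}

\section{The case of odd dimension and open questions}\label{sec:odd}

\subsection{The parity of the dimension}

Property \eqref{eq:kahler} cannot hold on a strict Calabi--Yau manifold of odd dimension. The argument is the one used by Oguiso for Picard number two \cite{Og14}.

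\begin{prop}
Let $d\geq3$. The following are equivalent:
\begin{enumerate}
\item there exist a strict Calabi--Yau manifold $X$ of dimension $d$, an automorphism $f$ of $X$, and real classes $\theta_\pm$ such that $f^*\theta_+=\lambda\theta_+$ and $f^*\theta_-=\nu^{-1}\theta_-$ with $\lambda,\nu>1$, and $\theta_++\theta_-$ is K\"ahler;
\item $d$ is even.
\end{enumerate}
\end{prop}

\begin{proof}
The implication (2)$\Rightarrow$(1) is \eqref{eq:kahler}. Assume (1), and put $\kappa=\theta_++\theta_-$ and $s=\log\nu/\log(\lambda\nu)\in(0,1)$.

A product $\theta_+^a\wedge\theta_-^{e-a}$ is an eigenvector of $f^*$ with eigenvalue $\lambda^a\nu^{a-e}$, or it is zero. It can pair non-trivially with an $f$-invariant class only if $a=se$.

We have $\int_X\kappa^d>0$. We also have $\int_Xc_2(X)\wedge\kappa^{d-2}>0$, because the Ricci-flat metric in $\kappa$ is not flat. Hence $sd$ and $s(d-2)$ are both integers. So $2s$ is an integer, $s=1/2$, and $d$ is even.
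\end{proof}

\subsection{Questions}

The results above say nothing about Question \ref{que:main} in odd dimension. Note also that our automorphisms are new geometrically, but their dynamical degrees are those of an automorphism of a hyperk\"ahler manifold. This suggests that a classification should be phrased in terms of the action on cohomology.

\begin{que}
Let $f$ be a primitive automorphism of positive entropy of a projective manifold of dimension $d$, which is not commensurable with an automorphism of a torus. Is $d$ even, and is $\lambda_p(f)=\lambda_1(f)^{\min(p,d-p)}$ for all $p$?
\end{que}

\begin{que}
Can $b_2=10$ be lowered in Theorem \ref{thmA}? In particular, does a strict Calabi--Yau manifold of even dimension $\geq4$ and Picard number two always have a finite automorphism group (compare \cite{Og14})?
\end{que}

\end{document}
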